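\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
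\newcommand{\avg}{\operatorname{avg}}

\title[Nevanlinna Zero Sets on Convex Domains]{Zero Sets of the Nevanlinna Class on Convex Domains of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Henkin--Skoda theorem on every bounded convex domain in $\C^n$: a divisor is the zero divisor of a function in the Nevanlinna class if and only if it satisfies the Blaschke condition. Nothing is assumed about the type or the regularity of the boundary. The result follows from a boundary $L^1$ estimate for the Poincar\'e--Lelong equation. We also show that finite type cannot replace convexity. The theorem fails on a real-analytic pseudoconvex domain of type $8$ in $\C^n$ for each $n\ge3$, and on a smooth pseudoconvex domain in $\C^2$.
\end{abstract}
\maketitle

\section{Introduction}

The main result of this paper is the following.

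\begin{thm}\label{MainThm}
Let $\Omega\subset\C^n$ be a bounded convex domain. A divisor $X$ in $\Omega$ is the zero divisor of a function in the Nevanlinna class $N(\Omega)$ if and only if $X$ satisfies the Blaschke condition.
\end{thm}

Here a divisor is a locally finite sum $X=\sum m_kX_k$ of irreducible complex hypersurfaces with positive integer multiplicities. The class $N(\Omega)$ consists of the holomorphic functions $f\not\equiv0$ for which $\log^+|f|$ has a harmonic majorant. To state the Blaschke condition, assume $0\in\Omega$, put $\delta(z):=\dist(z,b\Omega)$ and $B_0:=B(0,\delta(0)/2)$, and let $\Gamma$ solve
\[
-\Delta\Gamma=|B_0|^{-1}\1_{B_0}\ \text{ in }\Omega,\qquad \Gamma=0\ \text{ on }b\Omega.
\]
Outside $B_0$ this is the Green function with pole at $0$. The Blaschke condition is
\begin{equation}\label{Eqn::Blaschke}
\sum_km_k\int_{X_k}\Gamma\,d\mathcal H^{2n-2}<\infty.
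\end{equation}
When $b\Omega\in C^2$ these are the classical notions: $\Gamma\approx\delta$, and $f\in N(\Omega)$ exactly when the integrals of $\log^+|f|$ over the surfaces $\{\delta=\eps\}$ stay bounded as $\eps\to0$ (see \cite{Stein}).

We deduce Theorem~\ref{MainThm} from an estimate for the equation $i\partial\dbar v=\theta$, where $\theta=i\partial\dbar u$ is any closed positive $(1,1)$-current. For a subharmonic function $u\not\equiv-\infty$ write $\Bc(u):=\int_\Omega\Gamma\,\Delta u$. Let $\omega$ be the harmonic measure of $\Omega$ at $0$.

\begin{thm}\label{StrMainThm}
Let $\Omega\ni0$ be a bounded convex domain in $\C^n$. There is a $C=C(\Omega)$ with the following property. For every plurisubharmonic $u$ on $\Omega$ with $\Bc(u)<\infty$, there are a pluriharmonic function $h$ and a harmonic function $U\ge0$ such that $v:=u-h$ satisfies
\[
v\le U,\qquad U(0)\le C\Bc(u),\qquad \sup_{3/4\le t<1}\int_{b\Omega}|v(tz)|\,d\omega(z)\le C\Bc(u).
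\]
\end{thm}

Both theorems become false if convexity is replaced by pseudoconvexity, even at finite type. Let $R$ be the rotation of $\C^n$ that multiplies $z_2$ by $e^{2\pi i/3}$.

\begin{thm}\label{CounterThm}
Each of the following domains contains a reduced divisor $X$ that satisfies the Blaschke condition and is not the zero divisor of any function in $N(\Omega)$.
\begin{enumerate}[(i)]
\item\label{Item::Counter::Finite} {\normalfont(Finite type)} For $n\ge3$, the real-analytic pseudoconvex domain of D'Angelo type $8$
\[
\Omega=\big\{|z_1|^2|z_2|^4+|z_1|^8+|z_2|^8+|z_3|^2+\dots+|z_n|^2<1\big\}.
\]
\item\label{Item::Counter::C2} {\normalfont(Dimension two)} A bounded smooth pseudoconvex domain $\Omega=\{\Phi(z_1)+|z_2|^2<1\}\subset\C^2$, where $\Phi$ is a suitable smooth radial subharmonic function.
\end{enumerate}
In both cases $X+RX+R^2X$ is the zero divisor of a function in $N(\Omega)$.
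\end{thm}

Henkin \cite{Henkin} and Skoda \cite{Skoda} proved that the Blaschke condition characterizes Nevanlinna zero sets on strongly pseudoconvex domains, subject to the necessary topological condition. The theorem was later extended as follows.
\begin{itemize}
\item Bonami--Charpentier \cite{BonamiCharpentier} treated complex ellipsoids, and Chang--Nagel--Stein \cite{CNS} treated pseudoconvex domains of finite type in $\C^2$.
\item Bruna--Charpentier--Dupain \cite{BCD} treated convex domains of finite strict type. Cumenge \cite{Cumenge} and Diederich--Mazzilli \cite{DM} covered all smooth convex domains of finite type, and Charpentier--Dupain--Mounkaila \cite{CDM} covered lineally convex domains of finite type.
\item Beyond finite type there are results for restricted classes of domains in $\C^2$, for example \cite{AhnCho,Ha}, and for Nevanlinna-type classes of the bidisc \cite{Charpentier}.
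\end{itemize}

We add some remarks on how our theorems compare with these.
\begin{itemize}
\item To our knowledge Theorem~\ref{MainThm} is new even for smooth convex domains in $\C^2$. It allows Levi-flat pieces, infinitely flat points and corners.
\item We know of no earlier smooth pseudoconvex domain on which the Henkin--Skoda theorem fails. Theorem~\ref{CounterThm} shows that the theorem of \cite{CNS} needs both of its hypotheses, $n=2$ and finite type. Du \cite{Du} recently disproved sup-norm estimates for $\dbar$ on finite type domains, by a different mechanism involving a singular curve.
\item In Theorem~\ref{CounterThm}, a subdivisor of a Nevanlinna divisor fails to be a Nevanlinna divisor. On these domains, therefore, no upper bound on size can characterize the zero sets.
\item Our solution $v$ does not depend linearly on $\theta$. We make no claim about zero sets of bounded functions, or about the class defined by the distinguished boundary of a polydisc.
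\end{itemize}

The proofs for convex domains of finite type solve a $d$-equation and then a $\dbar$-equation, the latter by an integral kernel. One source of kernels is the support function used by Diederich--Fischer--Forn\ae ss \cite{DFF}, which also gives the optimal Sobolev and H\"older estimates of Yao \cite{Yao}. This scheme requires the complex tangential mass of $\theta$, normalized at each dyadic distance from $b\Omega$, to be summable over all scales. On a Levi-flat piece of boundary this already fails for $\theta=i\partial\dbar|z|^2$.

We use no kernel, and we improve a given solution instead. Suppose $v$ is controlled in the mean by a weight $\mu=\sum c_i|F_i|^2$, where the $F_i$ are holomorphic peak functions. We cut off the deep negative part of $v$ and obtain a function $w$ with $w/\mu$ bounded. Since $\log\mu$ is plurisubharmonic, the Donnelly--Fefferman estimate applies, with curvature supplied by $e^{cw/\mu}$. It gives a pluriharmonic $h$ such that, roughly,
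\[
\int_\Omega|\nabla(w-h)|^2\,\frac{\Gamma}{\mu}\lesssim\Bc(v).
\]
This is a square function bound, so the scales are summed in $\ell^2$ rather than $\ell^1$. It controls the maximal function of $w-h$. A covering argument then produces a weight for $v-h$ that is at most half as large as $\mu$, up to an error $C\Bc(v)$.

Several ingredients are classical. Products of linear functions have long been used to estimate invariant metrics on convex domains, see \cite{NPZ}. The potential in Lemma~\ref{Lem::Box} is the universal barrier of Nesterov--Nemirovskii \cite{NN}. Our covering argument is modeled on the atomic decomposition of tent spaces \cite{CMS} and on covering lemmas for sections of convex functions \cite{CG}. Passing between Brownian and nontangential maximal functions goes back to \cite{BGS}. Iterating an $L^2$ estimate with a weight built from the previous solution is in the spirit of Berndtsson--P\u aun \cite{BP}. The counterexamples transplant Lindel\"of's phenomenon for entire functions of integer order \cite[Chapter~2]{Boas}.

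Here is the plan of the paper. Section~\ref{Section::Weights} constructs the weights and states the key estimate, Proposition~\ref{Prop::Key}. Section~\ref{Section::BM} turns maximal function bounds into weights. Section~\ref{Section::Dbar} carries out the truncation and the $\dbar$-estimate. Theorems~\ref{MainThm} and \ref{StrMainThm} are proved in Section~\ref{Section::Proof}, and Theorem~\ref{CounterThm} in Section~\ref{Section::Counter}.

We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on $\Omega$, and $x\approx y$ if also $y\lesssim x$. Volume is denoted by $|\cdot|$, and $\avg_Af:=|A|^{-1}\int_Af$. For a real function $f$ and $\xi\in\C^n$ we put $\partial f(\xi):=\sum f_{z_j}\xi_j$ and $\Lc f(\xi):=\sum f_{z_j\bar z_k}\xi_j\bar\xi_k$, so that $\Delta f=4\tr\Lc f$. We abbreviate plurisubharmonic to psh.

\section{The Construction of Weights}\label{Section::Weights}

Until the end of Section~\ref{Section::Proof}, $\Omega$ is a bounded convex domain containing $0$. The function $\delta$ is concave on $\Omega$, and the Minkowski functional $p$ of $\Omega$ satisfies $1-p\approx\delta$.

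We use the Riesz decomposition in the following form. Let $s\not\equiv-\infty$ be subharmonic on $\Omega$ and let $3/4\le t<1$. The integral $\int_{b\Omega}s(tz)\,d\omega$ is the value at $0$ of the least harmonic majorant of $s$ on $t\Omega$. That value is also the mean of the majorant over $B_0$. Hence
\begin{equation}\label{Eqn::Riesz}
\avg_{B_0}s\le\int_{b\Omega}s(tz)\,d\omega(z)\ \nearrow\ \avg_{B_0}s+\Bc(s)\qquad\text{as }t\nearrow1.
\end{equation}
In particular $s$ has a harmonic majorant if and only if $\Bc(s)<\infty$. If $s\le U$ with $U\ge0$ harmonic, then $|s|\le2U-s$, so
\begin{equation}\label{Eqn::Riesz2}
\int_{b\Omega}|s(tz)|\,d\omega(z)\le2U(0)-\avg_{B_0}s.
\end{equation}

\begin{defn}
For $z\in\Omega$, let $P_z$ be the compact convex set of $\C$-linear functionals $\ell$ with $\re\ell(x-z)\le1$ for all $x\in\Omega$. Put
\[
|\xi|_z:=\max_{\ell\in P_z}|\ell(\xi)|,\qquad D(z):=\{\xi:|\xi|_z<1\},\qquad Q_b(z):=z+bD(z).
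\]
We fix $a:=1/(16n)$ and write $Q(z):=Q_a(z)$ and $Q'(z):=Q_{2a}(z)$.
\end{defn}

By the Hahn--Banach theorem, $D(z)$ is the largest balanced open set with $z+D(z)\subset\Omega$. Its inradius is $\delta(z)$, so $|\xi|_z\le|\xi|/\delta(z)$. For each $z$ we choose $\ell_{z,1},\dots,\ell_{z,n}\in P_z$ whose determinant has maximal modulus.

\begin{lem}\label{Lem::Box}
Let $x,z\in\Omega$ and $\xi\in\C^n$.
\begin{enumerate}[(i)]
\item\label{Item::Box::Slow} $(1-|x-z|_z)|\xi|_x\le|\xi|_z\le(1+|x-z|_z)|\xi|_x$. In particular, if $x\in Q_{1/2}(z)$, then $|\xi|_x$ and $\delta(x)$ are within a factor $2$ of $|\xi|_z$ and $\delta(z)$.
\item\label{Item::Box::Basis} $\max_k|\ell_{z,k}(\xi)|\le|\xi|_z\le\sum_k|\ell_{z,k}(\xi)|$. There is a Hermitian ellipsoid $\Ec_z$ with $\Ec_z\subset D(z)\subset n\Ec_z$.
\item\label{Item::Box::Fubini} For measurable $f\ge0$ we have $\int_\Omega f\approx\int_\Omega(\avg_{Q(z)}f)\,dz\approx\int_\Omega(\avg_{Q'(z)}f)\,dz$.
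\item\label{Item::Box::Barrier} The smooth function $\varphi(z):=\log|P_z|$ satisfies $|\partial\varphi(\xi)|\lesssim|\xi|_z$ and $\Lc\varphi(\xi)\gtrsim|\xi|_z^2$ at $z$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{Item::Box::Slow} If $\ell\in P_z$ and $y\in\Omega$, then $\re\ell(y-x)\le1+|x-z|_z$. This gives the second inequality. The first is trivial when $|x-z|_z\ge1$. Otherwise it follows from $x+(1-|x-z|_z)D(z)\subset z+D(z)\subset\Omega$.

\ref{Item::Box::Basis} By Cramer's rule, every $\ell\in P_z$ equals $\sum c_k\ell_{z,k}$ with $|c_k|\le1$. This gives the inequalities. Take $\Ec_z:=\{\xi:\sum|\ell_{z,k}(\xi)|^2<1/n\}$.

\ref{Item::Box::Fubini} For $b\in\{a,2a\}$, part \ref{Item::Box::Slow} gives $Q_{b/2}(x)\subset\{z:x\in Q_b(z)\}\subset Q_{2b}(x)$, and $|Q_b(z)|\approx|Q_b(x)|$ on these sets. Apply Fubini's theorem.

\ref{Item::Box::Barrier} For small $\eta\in\C^n$, the map $\ell\mapsto\ell/(1-\re\ell(\eta))$ takes $P_z$ onto $P_{z+\eta}$. Computing its Jacobian gives
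\[
|P_{z+\eta}|=\int_{P_z}(1-\re\ell(\eta))^{-2n-1}d\ell.
\]
Therefore $\partial\varphi(\xi)=\frac{2n+1}2\avg_{P_z}\ell(\xi)$ and
\[
\Lc\varphi(\xi)=\tfrac{(2n+1)(2n+2)}4\avg_{P_z}|\ell(\xi)|^2-\tfrac{(2n+1)^2}4\big|\avg_{P_z}\ell(\xi)\big|^2\ge\tfrac{2n+1}4\avg_{P_z}|\ell(\xi)|^2.
\]
Choose $\ell_0\in P_z$ with $|\ell_0(\xi)|=|\xi|_z$. On $\frac34\ell_0+\frac14P_z\subset P_z$ we have $|\ell(\xi)|\ge\frac12|\xi|_z$. So the last average is $\gtrsim|\xi|_z^2$.
\end{proof}

\begin{lem}\label{Lem::Green}
There is an $N_0=N_0(\Omega)>0$ such that the following hold.
\begin{enumerate}[(i)]
\item\label{Item::Green::Hom} $\Gamma(sx+(1-s)y)\gtrsim s^{N_0}\Gamma(x)$ for $x\in\Omega$, $y\in\overline\Omega$ and $0<s\le1$.
\item\label{Item::Green::Growth} $\Gamma(x)\lesssim(1+|x-z|_z)^{N_0}\Gamma(z)$ for $x,z\in\Omega$. In particular $\Gamma\approx\Gamma(z)$ on $Q_{1/2}(z)$.
\item\label{Item::Green::Concave} There is a log-concave function $\widetilde\Gamma$ on $\Omega$ with $\widetilde\Gamma\approx\Gamma$.
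\end{enumerate}
\end{lem}

\begin{proof}
\ref{Item::Green::Hom} First let $s\ge1/2$. The function $x\mapsto\Gamma(sx+(1-s)y)$ is positive and superharmonic on $\Omega$. It is $\gtrsim1$ on $\overline B_0$, because there $\delta(sx+(1-s)y)\ge\delta(0)/4$. The function $\Gamma$ is bounded, harmonic off $\overline B_0$, and zero on $b\Omega$. So the maximum principle gives the claim for $s\ge1/2$. The general case follows by composing homotheties with center $y$.

\ref{Item::Green::Growth} Let $\rho:=|x-z|_z>0$. Then $y:=z-(x-z)/\rho$ lies in $\overline\Omega$, and $z=sx+(1-s)y$ with $s=1/(1+\rho)$. Apply \ref{Item::Green::Hom}. If $x\in Q_{1/2}(z)$, then $|z-x|_x\le1$, so we may also exchange $x$ and $z$.

\ref{Item::Green::Concave} Let $\log\widetilde\Gamma$ be the concave envelope of $\log\Gamma$. By Carath\'eodory's theorem, $\widetilde\Gamma(x)$ is the supremum of $\prod\Gamma(x_i)^{s_i}$ over convex combinations $x=\sum s_ix_i$ of at most $2n+2$ points of $\Omega$. By \ref{Item::Green::Hom}, each such product is $\lesssim\Gamma(x)\prod s_i^{-N_0s_i}\le(2n+2)^{N_0}\Gamma(x)$.
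\end{proof}

Fix an integer $N$ with $2N>N_0+2n$. For a subharmonic function $s\ge0$ put $\|s\|:=\avg_{B_0}s+\Bc(s)$. By \eqref{Eqn::Riesz}, this is the value at $0$ of the least harmonic majorant of $s$.

\begin{defn}
For $\zeta\in\Omega$ define the peak function
\[
F_\zeta(x):=\prod_{k=1}^n\big(2-\ell_{\zeta,k}(x-\zeta)\big)^{-N},\qquad x\in\Omega.
\]
Let $\Ms$ be the cone of countable sums $\mu=\sum_ic_i|F_{\zeta_i}|^2$ with $c_i\ge0$ and $\|\mu\|=\sum_ic_i\big\||F_{\zeta_i}|^2\big\|<\infty$.
\end{defn}

By Harnack's inequality for the harmonic majorants, such a series converges locally uniformly. So $\mu$ is the squared norm of a holomorphic map into $\ell^2$. In particular it is smooth, and it is either positive or identically zero.

\begin{lem}\label{Lem::Weight}
Let $\zeta,x\in\Omega$ and $0\ne\mu\in\Ms$.
\begin{enumerate}[(i)]
\item\label{Item::Weight::Peak} $|F_\zeta(x)|\ge(2+|x-\zeta|_\zeta)^{-nN}$ and $\big\||F_\zeta|^2\big\|\lesssim\Gamma(\zeta)|Q(\zeta)|\delta(\zeta)^{-2}$.
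\item\label{Item::Weight::Psh} $\log\mu$ and $\Delta\mu$ are psh.
\item\label{Item::Weight::Der} At $x$ we have $|\partial\mu(\xi)|\lesssim\mu|\xi|_x$ and $0\le\Lc\mu(\xi)\lesssim\mu|\xi|_x^2$. In particular $\mu\approx\mu(x)$ on $Q_{1/2}(x)$.
\item\label{Item::Weight::Rad} $\mu(tx)\lesssim\mu(x)$ for $0\le t\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ell_k:=\ell_{\zeta,k}$ and $A_k(x):=2-\ell_k(x-\zeta)$. Then $\re A_k\ge1$ on $\Omega$ and $\|\ell_k\|\le1/\delta(\zeta)$.

\ref{Item::Weight::Peak} The lower bound is immediate. Lemma~\ref{Lem::Box} \ref{Item::Box::Basis} gives $\max_k|A_k(x)|\gtrsim1+|x-\zeta|_\zeta$, so $|F_\zeta(x)|\lesssim(1+|x-\zeta|_\zeta)^{-N}$. Also $|\nabla F_\zeta|\lesssim|F_\zeta|/\delta(\zeta)$, and $\Gamma\gtrsim1$ on $B_0$. By Lemma~\ref{Lem::Green} \ref{Item::Green::Growth},
\[
\big\||F_\zeta|^2\big\|\lesssim\frac1{\delta(\zeta)^2}\int_\Omega\Gamma|F_\zeta|^2\lesssim\frac{\Gamma(\zeta)}{\delta(\zeta)^2}\int_{\C^n}(1+|\xi|_\zeta)^{N_0-2N}d\xi\approx\frac{\Gamma(\zeta)|Q(\zeta)|}{\delta(\zeta)^2}.
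\]

\ref{Item::Weight::Psh} Both $\mu$ and $\Delta\mu=4\sum_{i,j}c_i|\partial_{z_j}F_{\zeta_i}|^2$ are sums of squared moduli of holomorphic functions.

\ref{Item::Weight::Der} We have $\ell_k/\re A_k(x)\in P_x$, so $|\partial F_\zeta(\xi)|\le nN|F_\zeta(x)||\xi|_x$. Summing gives both bounds. For the last claim, integrate $\partial\log\mu$ along segments and use Lemma~\ref{Lem::Box} \ref{Item::Box::Slow}.

\ref{Item::Weight::Rad} The ball $B(tx,(1-t)\delta(0))$ lies in $\Omega$, so $\re A_k(tx)\ge(1-t)\delta(0)\|\ell_k\|$. Hence $|A_k(x)|\le|A_k(tx)|+(1-t)|\ell_k(x)|\lesssim|A_k(tx)|$.
\end{proof}

We measure the local size of a function $f$ by
\[
Mf(z):=\big(\avg_{Q(z)}|f|^{1/3}\big)^3.
\]
Note that $M(f+g)\le4(Mf+Mg)$ and $Mf(z)\le\avg_{Q(z)}|f|$. The key estimate is the following.

\begin{prop}[Halving the weight]\label{Prop::Key}
There is a $C=C(\Omega)$ with the following property. Let $v$ be a smooth psh function on $\Omega$ with $\Bc(v)<\infty$, and let $0\ne\mu\in\Ms$ satisfy $Mv\le\mu$. Then there are a pluriharmonic function $h$ and a weight $0\ne\mu'\in\Ms$ such that
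\[
M(v-h)\le\mu'\qquad\text{and}\qquad\|\mu'\|\le\tfrac12\|\mu\|+C\Bc(v).
\]
\end{prop}

Its proof occupies the next two sections and is completed in Section~\ref{Section::Proof}.

\section{Estimates via Brownian Motion}\label{Section::BM}

Let $Z_t$ be the Brownian motion in $\C^n$ with generator $\Delta$, and let $\tau$ be its exit time from $\Omega$. We write $\Pb_x,\E_x$ when $Z_0=x$, and $\Pb,\E$ when $Z_0$ is uniformly distributed on $B_0$. Then
\begin{equation}\label{Eqn::Occupation}
\E\int_0^\tau m(Z_t)\,dt=\int_\Omega m\,\Gamma\qquad\text{for all Borel }m\ge0.
\end{equation}
For continuous $f$ on $\Omega$ put $f^*:=\sup_{t<\tau}|f(Z_t)|$. We use two standard facts, see \cite[Chapters II and IV]{RY}. One is Doob's $L^2$ maximal inequality. The other is Davis's inequality $\E\sup_t|Y_t|\lesssim\E\langle Y\rangle_\infty^{1/2}$, valid for continuous local martingales with $Y_0=0$.

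\begin{lem}\label{Lem::Davis}
Let $0\ne\mu\in\Ms$. Then $\E\mu^*\le4\|\mu\|$. Moreover, every $f\in C^\infty(\Omega;\R)$ with $\avg_{B_0}f=0$ satisfies
\[
\E f^*\lesssim\int_\Omega\Gamma|\Delta f|+\|\mu\|^{1/2}\Big(\int_\Omega|\nabla f|^2\,\frac\Gamma\mu\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
The function $\mu^{1/2}$ is subharmonic. Doob's inequality, applied up to the exit time from $t\Omega$, gives the first claim as $t\to1$.

By It\^o's formula, $f(Z_t)=f(Z_0)+Y_t+\int_0^t\Delta f(Z_s)\,ds$ for $t<\tau$. Here $Y$ is a local martingale with
\[
\langle Y\rangle_\tau=2\int_0^\tau|\nabla f|^2(Z_t)\,dt\le2\mu^*\int_0^\tau\frac{|\nabla f|^2}\mu(Z_t)\,dt.
\]
Davis's inequality, the Cauchy--Schwarz inequality and \eqref{Eqn::Occupation} bound $\E\sup|Y|$ by the second term on the right side. The drift is bounded by the first term. Finally, Poincar\'e's inequality gives $\E|f(Z_0)|\lesssim\int_{B_0}|\nabla f|$. Since $\Gamma\approx1$ on $B_0$, this is also bounded by the second term.
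\end{proof}

Call a Borel function $m\ge0$ a \emph{Carleson density} with constant $K$ if $\E_x\int_0^\tau m(Z_t)\,dt\le K$ for all $x\in\Omega$. For continuous $f$, apply \eqref{Eqn::Occupation} and the strong Markov property at the first entrance into $\{|f|>s\}$. This gives
\begin{equation}\label{Eqn::Carleson}
\int_{\{|f|>s\}}m\,\Gamma\le K\,\Pb(f^*>s),\qquad\text{and therefore}\qquad\int_\Omega|f|\,m\,\Gamma\le K\,\E f^*.
\end{equation}

The \emph{shadow} of $\zeta\in\Omega$ is the nonempty relatively open set
\[
S(\zeta):=\{y\in b\Omega:ty\in Q'(\zeta)\text{ for some }0\le t<1\}.
\]

\begin{lem}\label{Lem::Shadow}
\begin{enumerate}[(i)]
\item\label{Item::Shadow::Layer} For each $\eps>0$, $\eps^{-2}\1_{\{\delta<\eps\}}$ is a Carleson density with constant $1/2$.
\item\label{Item::Shadow::Pack} If the shadows $S(\zeta_i)$ are pairwise disjoint, then $\sum_i\delta(\zeta_i)^{-2}\1_{Q(\zeta_i)}$ is a Carleson density with constant $\lesssim1$.
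\item\label{Item::Shadow::Engulf} If $S(x)\cap S(\zeta)\ne\varnothing$ and $\delta(x)\le2\delta(\zeta)$, then $|F_\zeta(x)|\gtrsim1$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{Item::Shadow::Layer} Let $\beta(s):=s/\eps-s^2/(2\eps^2)$ for $s\le\eps$, and $\beta(s):=1/2$ for $s\ge\eps$. Since $\delta$ is concave and $|\nabla\delta|=1$ almost everywhere, $-\Delta(\beta\circ\delta)\ge\eps^{-2}\1_{\{\delta<\eps\}}$ as distributions. So the Green potential of the right side is at most $\beta\circ\delta\le1/2$.

\ref{Item::Shadow::Pack} We first show that
\begin{equation}\label{Eqn::Exit}
\Pb_x\big(Z_\tau\in S(\zeta)\big)\gtrsim1\qquad\text{for }x\in\overline{Q(\zeta)}.
\end{equation}
Let $\eps:=a\delta(\zeta)$, so that $B(x,\eps)\subset Q'(\zeta)$. Write $x=t_0y_0$ with $y_0\in b\Omega$ and $t_0=p(x)$, and put $x':=(1+\eps/\delta(0))y_0$. A supporting hyperplane at $y_0$ shows that $B(x',\eps)\cap\Omega=\varnothing$. Also $|x'-x|\lesssim\eps$. By scaling, with probability $\gtrsim1$ the path from $x$ reaches $B(x',\eps)$ before it leaves the $\eps$-neighborhood of the segment $[x,x']$. On this event $|Z_\tau-sy_0|<\eps$ for some $s\ge t_0$. Then $tZ_\tau\in B(x,\eps)$ for $t=t_0/s$, where we take $t=0$ if $t_0=0$. This proves \eqref{Eqn::Exit}.

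Since $Q(\zeta)\subset\{\delta<2\delta(\zeta)\}$, part \ref{Item::Shadow::Layer}, the strong Markov property and \eqref{Eqn::Exit} give, for every $x\in\Omega$,
\[
\E_x\int_0^\tau\delta(\zeta)^{-2}\1_{Q(\zeta)}(Z_t)\,dt\lesssim\Pb_x\big(Z\text{ enters }Q(\zeta)\text{ before }\tau\big)\lesssim\Pb_x\big(Z_\tau\in S(\zeta)\big).
\]
Now sum over $\zeta=\zeta_i$.

\ref{Item::Shadow::Engulf} Choose $y\in b\Omega$ with $ty\in Q'(x)$ and $t'y\in Q'(\zeta)$. Both $1-t$ and $1-t'$ are $\lesssim\delta(\zeta)$. Hence $|ty-t'y|_\zeta\lesssim1$, and so $|ty-\zeta|_\zeta\lesssim1$. By Lemma~\ref{Lem::Box} \ref{Item::Box::Slow},
\[
|x-ty|_\zeta\le(1+|ty-\zeta|_\zeta)\,|x-ty|_{ty}\lesssim1.
\]
Thus $|x-\zeta|_\zeta\lesssim1$, and Lemma~\ref{Lem::Weight} \ref{Item::Weight::Peak} applies.
\end{proof}

\begin{prop}[Majorants]\label{Prop::Majorant}
Let $f$ be continuous on $\Omega$ with $\E f^*<\infty$. Then there is a $\mu_f\in\Ms$ with $Mf\le\mu_f$ and $\|\mu_f\|\lesssim\E f^*$.
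\end{prop}

\begin{proof}
For $k\in\Z$ let $\beta_k(z):=|Q(z)\cap\{|f|>2^k\}|/|Q(z)|$. For integers $j\ge0$ let $A_{jk}:=\{z\in\Omega:\beta_k(z)\ge2^{-j}\}$.

Fix $j$ and $k$. Go through the layers $\{2^{-l-1}<\delta\le2^{-l}\}$ in order of increasing $l$. In each layer choose a maximal set of points of $A_{jk}$ whose shadows are disjoint from one another and from the shadows chosen earlier. This yields a countable set $\{\zeta_i\}\subset A_{jk}$ with disjoint shadows. By maximality and Lemma~\ref{Lem::Shadow} \ref{Item::Shadow::Engulf}, the function $\mu_{jk}:=\sum_i|F_{\zeta_i}|^2$ is $\gtrsim1$ on $A_{jk}$.

Put $m:=\sum_i\delta(\zeta_i)^{-2}\1_{Q(\zeta_i)}$. By Lemma~\ref{Lem::Weight} \ref{Item::Weight::Peak}, Lemma~\ref{Lem::Shadow} \ref{Item::Shadow::Pack} and \eqref{Eqn::Carleson},
\[
\|\mu_{jk}\|\lesssim\sum_i\frac{\Gamma(\zeta_i)|Q(\zeta_i)|}{\delta(\zeta_i)^2}\lesssim2^j\int_{\{|f|>2^k\}}m\,\Gamma\lesssim2^j\,\Pb(f^*>2^k).
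\]
Hence $\mu:=\sum_{j,k}4^{-j}2^k\mu_{jk}$ belongs to $\Ms$, and $\|\mu\|\lesssim\sum_k2^k\Pb(f^*>2^k)\lesssim\E f^*$.

Fix $z$. If $\beta_k(z)>0$, choose $j$ with $2^{-j}\le\beta_k(z)<2^{1-j}$. Then $z\in A_{jk}$, so $\mu(z)\gtrsim2^k\beta_k(z)^2$. It follows that
\[
\avg_{Q(z)}|f|^{1/3}\lesssim\sum_k2^{k/3}\beta_k(z)\lesssim\sum_k2^{k/3}\min\big(1,(2^{-k}\mu(z))^{1/2}\big)\lesssim\mu(z)^{1/3}.
\]
Take $\mu_f$ to be a large constant multiple of $\mu$.
\end{proof}

\section{Truncation and a Weighted $\dbar$-Estimate}\label{Section::Dbar}

In this section $v$ and $\mu$ satisfy the hypotheses of Proposition~\ref{Prop::Key}. No constant depends on $v$, on $\mu$, or on the parameter $L$ introduced below.

\begin{lem}\label{Lem::Local}
There are $C_1\ge1$ and $c_1>0$ such that $v\le C_1\mu$ on $\Omega$, and $\avg_{Q(z)}e^{c_1|v|/\mu}\lesssim1$ for all $z\in\Omega$.
\end{lem}

\begin{proof}
Let $s\ge0$ be continuous and subharmonic near the closed unit ball $\overline B$. We recall the Fefferman--Stein inequality $s(0)^{1/3}\lesssim\int_Bs^{1/3}$, see \cite{FS}. To prove it, let $x_0$ maximize $(1-|x|)^{6n}s(x)$ and put $d:=1-|x_0|$. Then $s\lesssim s(x_0)$ on $B(x_0,d/2)$. The mean value inequality gives $s(x_0)\lesssim d^{-2n}s(x_0)^{2/3}\int_Bs^{1/3}$. Hence $s(0)^{1/3}\le d^{2n}s(x_0)^{1/3}\lesssim\int_Bs^{1/3}$.

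Apply this to $s=v^+$ in complex affine coordinates in which $z+a\Ec_z$ is the unit ball. We get $v(z)\lesssim Mv(z)\le\mu(z)$, which is the first claim.

It follows that $v\lesssim\mu(z)$ on $Q_{1/2}(z)$. Since $Mv(z)\le\mu(z)$, there is an $x\in Q(z)$ with $v(x)\ge-\mu(z)$. Our choice of $a$ gives
\[
Q(z)\subset x+\tfrac18\Ec_z\qquad\text{and}\qquad x+\tfrac14\Ec_z\subset Q_{1/2}(z).
\]
By \cite[Theorem~4.4.5]{Hormander}, every psh function $s<1$ on the unit ball with $s(0)=0$ satisfies $\int_{B(0,1/2)}e^{-s}\le C(n)$. Apply this on $x+\frac14\Ec_z$ to $s=(v-v(x))/(C\mu(z))$, with $C$ large. Since $\mu\approx\mu(z)$ on $Q(z)$, the second claim follows.
\end{proof}

Let $L\ge C_1$ and $\Sigma:=\{v<-L\mu\}$. By Lemma~\ref{Lem::Local} there is a $c>0$ such that
\begin{equation}\label{Eqn::Tail}
|\Sigma\cap Q(z)|\lesssim e^{-cL}|Q(z)|,\qquad\avg_{Q(z)}(|v|\1_\Sigma)\lesssim e^{-cL}\mu(z).
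\end{equation}
Choose a smooth convex function $\chi$ on $\R$ that equals $s$ for $s\ge-L$ and is constant for $s\le-2L$. Then $0\le\chi'\le1$, $\chi\ge-2L$, and $0\le s\chi'(s)-\chi(s)\le2L\1_{\{s<-L\}}$. Define
\[
\sigma:=v/\mu,\qquad w:=\mu\,\chi(\sigma),\qquad r:=w-v.
\]
These are smooth functions, and
\begin{equation}\label{Eqn::TruncBounds}
|w|\le2L\mu,\qquad0\le r\le|v|\1_\Sigma.
\end{equation}
Differentiating gives $\Lc w=\Theta_1-\Theta_2$, where the two Hermitian forms
\[
\Theta_1:=\chi'(\sigma)\,\Lc v+\mu\chi''(\sigma)\,|\partial\sigma|^2,\qquad\Theta_2:=\big(\sigma\chi'(\sigma)-\chi(\sigma)\big)\Lc\mu
\]
are nonnegative, and $\Theta_2\le2L\1_\Sigma\,\Lc\mu$. Put
\[
\Theta:=\Theta_1+\Theta_2,\qquad I:=\int_\Omega\Gamma\tr\Theta.
\]
The next lemma says that the truncation adds little mass.

\begin{lem}\label{Lem::Mass}
$I\lesssim\Bc(v)+Le^{-cL}\|\mu\|$.
\end{lem}

\begin{proof}
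For $x\in Q(z)$, the set $x+aD(z)$ is balanced about $x$ and lies in $Q'(z)$. Since $\Delta\mu$ is psh, this gives $\sup_{Q(z)}\Delta\mu\lesssim\avg_{Q'(z)}\Delta\mu$. Recall that $\Gamma\approx\Gamma(z)$ on $Q'(z)$. By Lemma~\ref{Lem::Box} \ref{Item::Box::Fubini} and \eqref{Eqn::Tail},
\begin{equation}\label{Eqn::Mass2}
\int_\Omega\Gamma\tr\Theta_2\lesssim L\int_\Sigma\Gamma\Delta\mu\lesssim Le^{-cL}\int_\Omega\avg_{Q'(z)}(\Gamma\Delta\mu)\,dz\lesssim Le^{-cL}\|\mu\|.
\end{equation}

To treat $\Theta_1$, let $\eps>0$ be small. Choose $\kappa_\eps\in C_c^\infty(\Omega;[0,1])$ that vanishes on $\{\delta<\eps\}$, equals $1$ on $\{\delta>3\eps\}$, and satisfies $|\nabla^k\kappa_\eps|\lesssim\eps^{-k}$ for $k=1,2$. Near $b\Omega$ the function $\Gamma$ is positive and harmonic, so $|\nabla\Gamma|\lesssim\Gamma/\delta$ there. Also $\Delta\Gamma\le0$ everywhere. Hence $\Delta(\kappa_\eps\Gamma)\le C\eps^{-2}\Gamma\1_{\{\delta\le3\eps\}}$. Since $r\ge0$,
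\[
\int_\Omega\kappa_\eps\Gamma\,\Delta r=\int_\Omega r\,\Delta(\kappa_\eps\Gamma)\lesssim\eps^{-2}\int_{\{\delta\le3\eps\}}r\,\Gamma\lesssim e^{-cL}\eps^{-2}\int_{\{\delta<6\eps\}}\mu\,\Gamma\lesssim e^{-cL}\|\mu\|.
\]
The second inequality uses Lemma~\ref{Lem::Box} \ref{Item::Box::Fubini}, \eqref{Eqn::Tail} and \eqref{Eqn::TruncBounds}. The third uses Lemma~\ref{Lem::Shadow} \ref{Item::Shadow::Layer}, \eqref{Eqn::Carleson} and Lemma~\ref{Lem::Davis}.

Now $4\tr\Theta_1=4\tr\Theta_2+\Delta v+\Delta r$. Multiply by $\kappa_\eps\Gamma$, integrate, and let $\eps\to0$. Fatou's lemma and \eqref{Eqn::Mass2} finish the proof.
\end{proof}

We use the Donnelly--Fefferman estimate \cite{DonnellyFefferman} in the following form, see \cite{Berndtsson,Blocki}.

\begin{thm}[Donnelly--Fefferman]\label{Thm::DF}
Let $\Omega$ be a bounded pseudoconvex domain and let $\phi$ be psh on $\Omega$. Let $\psi$ be smooth and strictly psh, with $|\partial\psi|^2\le K\Lc\psi$ as Hermitian forms. For every smooth $\dbar$-closed $(0,1)$-form $\alpha=\sum\alpha_kd\bar z_k$ there is a $g$ with $\dbar g=\alpha$ and
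\[
\int_\Omega|g|^2e^{-\phi}\le C_0K\int_\Omega|\alpha|_\psi^2\,e^{-\phi},\qquad|\alpha|_\psi^2:=\sup_{\xi\ne0}\frac{|\sum\alpha_k\bar\xi_k|^2}{\Lc\psi(\xi)},
\]
provided the right side is finite. Here $C_0$ is an absolute constant.
\end{thm}

\begin{prop}\label{Prop::Gradient}
There is a pluriharmonic function $h$ on $\Omega$ such that $\displaystyle\int_\Omega|\nabla(w-h)|^2\,\frac\Gamma\mu\lesssim LI$.
\end{prop}

\begin{proof}
Put $W:=\Gamma/\mu$.

\emph{Step 1: the curvature.} Let $y:=w/(2L\mu)$, so that $|y|\le1$. Expanding the Levi form of $w=2L\mu y$ gives
\[
\Lc y(\xi)=\frac{\Theta(\xi)-2\Theta_2(\xi)}{2L\mu}-\frac2\mu\re\big(\partial\mu(\xi)\overline{\partial y(\xi)}\big)-\frac y\mu\Lc\mu(\xi).
\]
By Lemma~\ref{Lem::Weight} \ref{Item::Weight::Der} and the bound $\Theta_2\le2L\Lc\mu$, at each point $z$ we have
\[
\Lc(e^y)(\xi)=e^y\big(\Lc y(\xi)+|\partial y(\xi)|^2\big)\ge e^y\Big(\frac{\Theta(\xi)}{2L\mu}+\frac12|\partial y(\xi)|^2-C|\xi|_z^2\Big).
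\]
Let $\psi:=e^y+C'\varphi$, with $\varphi$ from Lemma~\ref{Lem::Box} \ref{Item::Box::Barrier} and $C'$ large. Then
\begin{equation}\label{Eqn::Curv}
\Lc\psi(\xi)\gtrsim\frac{\Theta(\xi)}{L\mu}+|\partial y(\xi)|^2+|\xi|_z^2.
\end{equation}
In particular $\psi$ is strictly psh and $|\partial\psi|^2\lesssim\Lc\psi$.

\emph{Step 2: solving $\dbar$.} Let $e_j$ be the standard basis of $\C^n$ and let $\alpha^j:=\dbar w_{z_j}$. The Cauchy--Schwarz inequality for $\Theta_1$ and $\Theta_2$ gives
\[
\Big|\sum_kw_{z_j\bar z_k}\bar\xi_k\Big|^2\le\Theta(e_j)\,\Theta(\xi).
\]
So $|\alpha^j|_\psi^2\lesssim L\mu\,\Theta(e_j)$ by \eqref{Eqn::Curv}. The function $\phi:=\log\mu-\log\widetilde\Gamma$ is psh and $e^{-\phi}\approx W$. Theorem~\ref{Thm::DF} therefore gives functions $g_j$ such that $H_j:=w_{z_j}-g_j$ is holomorphic and
\begin{equation}\label{Eqn::g}
\int_\Omega|g|^2W\lesssim LI,\qquad g=(g_1,\dots,g_n).
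\end{equation}

\emph{Step 3: making $\sum H_jdz_j$ closed.} The functions
\[
\Xi_{kj}:=\partial_{z_k}H_j-\partial_{z_j}H_k=\partial_{z_j}g_k-\partial_{z_k}g_j
\]
are holomorphic. Write $\Xi_{kj}(z)$ as its average against a radial bump function on $B(z,a\delta(z))\subset Q(z)$, and integrate by parts. Since $W\approx W(z)$ on this ball,
\[
\delta(z)^2|\Xi(z)|^2W(z)\lesssim\avg_{B(z,a\delta(z))}(|g|^2W).
\]
We also have $W\approx W(0)$ on $\frac12\Omega$, by Lemma~\ref{Lem::Weight} \ref{Item::Weight::Der}. So \eqref{Eqn::g} and Fubini's theorem give
\begin{equation}\label{Eqn::Xi}
\int_\Omega\delta^2|\Xi|^2W\lesssim LI,\qquad W(0)\sup_{\frac12\Omega}|\Xi|^2\lesssim LI.
\end{equation}

Define the holomorphic function $G(z):=\int_0^1\sum_jz_jH_j(tz)\,dt$. Comparing its derivatives with the identity $H_k(z)=\int_0^1\frac d{dt}\big(tH_k(tz)\big)\,dt$, we find
\[
E_k(z):=G_{z_k}(z)-H_k(z)=\int_0^1t\sum_jz_j\,\Xi_{kj}(tz)\,dt.
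\]
Write $z=s\eta$ with $\eta\in b\Omega$ and $0\le s<1$. Then $|E(s\eta)|\lesssim\int_0^s|\Xi(t\eta)|\,dt$. By Lemmas~\ref{Lem::Green} \ref{Item::Green::Hom} and \ref{Lem::Weight} \ref{Item::Weight::Rad}, $W(z)\lesssim W(tz)$ for $\frac12\le t\le1$. In particular $W\lesssim W(0)$ on $\Omega$. Hence
\[
\big(|E|W^{1/2}\big)(s\eta)\lesssim(LI)^{1/2}+\1_{\{s>1/2\}}\int_{1/2}^s\big(|\Xi|W^{1/2}\big)(t\eta)\,dt.
\]
Hardy's inequality states that $\int_{1/2}^1\big(\int_{1/2}^sF\big)^2ds\le4\int_{1/2}^1(1-s)^2F(s)^2ds$ for $F\ge0$. In our coordinates the volume form is $s^{2n-1}ds\,d\nu(\eta)$ for a finite measure $\nu$ on $b\Omega$, and $1-s\approx\delta(s\eta)$. Together with \eqref{Eqn::Xi}, this gives $\int_\Omega|E|^2W\lesssim LI$.

Take $h:=2\re G$. Then $(w-h)_{z_k}=g_k-E_k$, and the proposition follows.
\end{proof}

\section{Proof of the Theorems}\label{Section::Proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Key}]
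Let $w$, $r$, $I$ and $h$ be as in Section~\ref{Section::Dbar}, and put $f:=w-h$. After adding a constant to $h$, we may assume $\avg_{B_0}f=0$. We have $|\Delta f|=|\Delta w|\le4\tr\Theta$. By Lemma~\ref{Lem::Davis} and Proposition~\ref{Prop::Gradient},
\[
\E f^*\lesssim I+(LI\|\mu\|)^{1/2}\lesssim L^2I+L^{-1}\|\mu\|.
\]
Let $\mu_f$ be the weight given by Proposition~\ref{Prop::Majorant}. By \eqref{Eqn::Tail} and \eqref{Eqn::TruncBounds}, $Mr\le Ce^{-cL}\mu$. Since $v-h=f-r$, we get
\[
M(v-h)\le\mu':=4\mu_f+4Ce^{-cL}\mu.
\]
This $\mu'$ is a nonzero element of $\Ms$. By Lemma~\ref{Lem::Mass},
\[
\|\mu'\|\lesssim L^2\Bc(v)+\big(L^{-1}+L^3e^{-cL}\big)\|\mu\|.
\]
The implied constant does not depend on $L$. Fix $L=L(\Omega)$ so large that the coefficient of $\|\mu\|$, including that constant, is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{StrMainThm}]
First suppose that $u$ is smooth and psh in a neighborhood of $\overline\Omega$. Define
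\[
A(u):=\inf\big\{\|\mu\|:0\ne\mu\in\Ms\text{ and }M(u-h)\le\mu\text{ for some pluriharmonic }h\big\}.
\]
This is finite, because $u$ is bounded and $|F_0|\gtrsim1$ on $\Omega$. Since $\Bc(u-h)=\Bc(u)$, Proposition~\ref{Prop::Key} gives $A(u)\le\frac12A(u)+C\Bc(u)$. Hence $A(u)\le2C\Bc(u)$.

Now let $u$ be general. If $\Bc(u)=0$, then $u$ is pluriharmonic and we take $h=u$. Otherwise fix a smooth probability density $\varrho$ with compact support in $B_0$, and for $\frac12\le t<1$ put
\[
u_t(z):=\int u(tz+(1-t)\xi)\,\varrho(\xi)\,d\xi.
\]
These functions are smooth and psh near $\overline\Omega$, and $u_t\to u$ in $L^1_{\rm loc}(\Omega)$ as $t\to1$. Lemma~\ref{Lem::Green} \ref{Item::Green::Hom} gives $\Gamma(z)\lesssim\Gamma(tz+(1-t)\xi)$, so $\Bc(u_t)\lesssim\Bc(u)$ by a change of variables. By the smooth case, there are pluriharmonic $h_t$ and nonzero $\mu_t\in\Ms$ with
\[
M(u_t-h_t)\le\mu_t,\qquad\|\mu_t\|\lesssim\Bc(u).
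\]

Let $U_t$ be the least harmonic majorant of $C_1\mu_t$, so that $U_t(0)\lesssim\Bc(u)$. By Lemma~\ref{Lem::Local}, the function $v_t:=u_t-h_t$ satisfies
\[
v_t\le U_t,\qquad\avg_{Q(z)}|v_t|\lesssim U_t(z)\quad\text{for all }z\in\Omega.
\]
By Harnack's inequality, the $v_t$ are bounded in $L^1_{\rm loc}(\Omega)$ and $\avg_{B_0}|v_t|\lesssim\Bc(u)$. So the $h_t$ are also bounded in $L^1_{\rm loc}(\Omega)$. Along a sequence $t\to1$ we therefore have $h_t\to h$ and $U_t\to U$ locally uniformly, with $h$ pluriharmonic and $U\ge0$ harmonic.

The psh function $v:=u-h$ satisfies $v\le U$ almost everywhere, hence everywhere. Moreover $U(0)+\avg_{B_0}|v|\lesssim\Bc(u)$. The boundary estimate now follows from \eqref{Eqn::Riesz2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Since $\Omega$ is convex, the second Cousin problem is solvable on it. So $X$ is the zero divisor of some holomorphic function $f_0$. By the Poincar\'e--Lelong formula, $\Bc(\log|f_0|)$ equals $2\pi$ times the sum in \eqref{Eqn::Blaschke}.

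If $f_0$ can be chosen in $N(\Omega)$, then this sum is finite by \eqref{Eqn::Riesz}. Conversely, if the sum is finite, apply Theorem~\ref{StrMainThm} to $u=\log|f_0|$ and write $h=\re G$ with $G$ holomorphic. Then $f:=f_0e^{-G}$ has zero divisor $X$, and $\log^+|f|\le U$.
\end{proof}

\begin{rem}
The same argument applies to $u=\frac12\log(|f_1|^2+|f_2|^2)$ with $f_1,f_2$ coprime. It shows that on a bounded convex domain, a meromorphic function $f_1/f_2$ of bounded characteristic, meaning $\Bc(u)<\infty$, is a quotient of two coprime Nevanlinna functions.
\end{rem}

\section{Counterexamples on Smooth Pseudoconvex Domains}\label{Section::Counter}

Both domains in Theorem~\ref{CounterThm} have the form
\[
\Omega=\{\Phi(z')+|z_n|^2<1\},\qquad z'=(z_1,\dots,z_{n-1}).
\]
In each case $\Phi\ge0$ is a smooth psh function of $|z_1|,\dots,|z_{n-1}|$ with $\Phi(0)=0$. It tends to $\infty$ at infinity, and its radial derivative is positive wherever $\Phi>0$. So $\Omega$ is a bounded smooth pseudoconvex complete Reinhardt domain, and $t\overline\Omega\subset\Omega$ for $t<1$. Formulas \eqref{Eqn::Riesz} and \eqref{Eqn::Riesz2} remain valid.

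The harmonic measure $\omega$ is invariant under the torus action and comparable to surface measure. In the coordinates $(z',\arg z_n)$ on $b\Omega$, surface measure has density $(1-\Phi+|\nabla\Phi|^2/4)^{1/2}\approx1$. Thus, for functions of $|z_1|,\dots,|z_n|$, integration against $\omega$ is comparable to integration over $\{\Phi<1\}\subset\C^{n-1}$ against Lebesgue measure.

We look for monomials $H$ with $\omega\{|H|>t\}\approx bt^{-2}$ over a long range of $t$. Then the quadratic term of $\log(1-H)$ is too large where $|H|$ is small. Removing it costs just as much where $|H|$ is large.

\begin{lem}\label{Lem::Resonance}
Let $H_j=c_jz^{\alpha_j}$, $j\ge1$, be nonconstant monomials, and let $b_j>0$ satisfy $\sum b_j<\infty$. Assume that:
\begin{enumerate}[(a)]
\item\label{Item::Res::Up} $\omega\{|H_j|>t\}\lesssim b_jt^{-2}$ for all $t>0$;
\item\label{Item::Res::Low} for large $j$, both $\int_{\{|H_j|\le1\}}|H_j|^2d\omega$ and $\int_{\{|H_j|\ge4\}}|H_j|^2d\omega$ are $\gtrsim j^3b_j$;
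\item\label{Item::Res::Conv} $\sum_jb_j^{-1}|H_j|$ converges locally uniformly in $\Omega$;
\item\label{Item::Res::Arith} $2\alpha_j\notin\Z\alpha_i$ for $i\ne j$, and $H_j\circ R=e^{\pm2\pi i/3}H_j$.
\end{enumerate}
Then $\Omega$ contains a divisor $X$ with all the properties stated in Theorem~\ref{CounterThm}.
\end{lem}

\begin{proof}
Let $n_j:=\lceil j^{-2}b_j^{-1}\rceil$, so that $\sum n_jb_j<\infty$. Choose numbers $\lambda_{jl}\in[\frac12,1]$, $1\le l\le n_j$, such that no two of the smooth hypersurfaces $\{\lambda_{jl}H_j=1\}$ share a component. This can be done one number at a time, since each step excludes only countably many values. By \ref{Item::Res::Conv}, the product
\[
f_0:=\prod_{j\ge1}\prod_{l=1}^{n_j}(1-\lambda_{jl}H_j)
\]
converges locally uniformly in $\Omega$. Let $X$ be its zero divisor, which is reduced.

By \ref{Item::Res::Arith}, the function $f_1:=f_0\cdot(f_0\circ R)\cdot(f_0\circ R^2)$ equals $\prod_{j,l}(1-\lambda_{jl}^3H_j^3)$. Hence $\log^+|f_1|$ is at most the subharmonic function $\sum_jn_j\log(1+|H_j|^3)$. By \ref{Item::Res::Up},
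\[
\int_{b\Omega}\log(1+|H_j|^3)\,d\omega\lesssim b_j\int_0^\infty\frac{dt}{1+t^3}\lesssim b_j.
\]
Since $|H_j(tz)|\le|H_j(z)|$, formula \eqref{Eqn::Riesz} shows that $f_1\in N(\Omega)$. Its zero divisor is $X+RX+R^2X$. This divisor satisfies the Blaschke condition, and hence so does $X$.

Suppose now that $X$ is the zero divisor of some $f\in N(\Omega)$. Then $f=f_0e^G$, where $G$ is holomorphic on $\Omega$ and is therefore the sum of its Taylor series. By \eqref{Eqn::Riesz2}, $\int_{b\Omega}\big|\log|f(tz)|\big|\,d\omega\le K$ for some $K$ and all $t\in[\frac34,1)$. Consider the Fourier coefficient
\[
u_j(z):=\frac1{(2\pi)^n}\int_{[0,2\pi]^n}\log\big|f(e^{i\theta_1}z_1,\dots,e^{i\theta_n}z_n)\big|\,e^{-2i\alpha_j\cdot\theta}\,d\theta.
\]
The coefficient of $e^{2is}$ in $\log|1-\zeta e^{is}|$ is $-\frac14\zeta^2\min(1,|\zeta|^{-4})$. By \ref{Item::Res::Arith}, the factors of $f_0$ built from $H_i$ with $i\ne j$ contribute nothing to $u_j$. The term $\re G$ contributes $\gamma_jH_j^2$ for some constant $\gamma_j$. Thus
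\[
u_j=(\gamma_j-T_j)H_j^2,\qquad T_j:=\frac14\sum_{l=1}^{n_j}\lambda_{jl}^2\min\big(1,|\lambda_{jl}H_j|^{-4}\big).
\]
Since $\omega$ is torus invariant, $\int_{b\Omega}|u_j(tz)|\,d\omega\le K$. Letting $t\to1$ gives
\[
\int_{b\Omega}|\gamma_j-T_j|\,|H_j|^2\,d\omega\le K.
\]
We have $T_j\ge n_j/16$ where $|H_j|\le1$, and $0\le T_j\le n_j/256$ where $|H_j|\ge4$. If $|\gamma_j|\le n_j/32$, then $|\gamma_j-T_j|\ge n_j/32$ on the first set. Otherwise $|\gamma_j-T_j|\ge n_j/64$ on the second. In either case \ref{Item::Res::Low} gives $K\gtrsim n_jj^3b_j\ge j$ for all large $j$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CounterThm} \ref{Item::Counter::Finite}]
Here $\Phi=|z_1|^2|z_2|^4+|z_1|^8+|z_2|^8+|z''|^2$, where $z''=(z_3,\dots,z_{n-1})$.

We first check the type. The defining function is $|g|^2-1$ with $g=(z_1z_2^2,z_1^4,z_2^4,z_3,\dots,z_n)$. Along a holomorphic curve $\gamma$ through $x\in b\Omega$, it is a harmonic function plus $|g\circ\gamma-g(x)|^2$. So it vanishes to order at most $2\operatorname{ord}(g\circ\gamma-g(x))\le8\operatorname{ord}(\gamma-x)$. The curve $t\mapsto(t,0,\dots,0,1)$ attains this bound.

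Put
\[
N_j:=2^{j^3},\qquad a_j:=N_j^{-5/32},\qquad H_j:=a_j^{-1}z_2z_n^{N_j},\qquad b_j:=N_j^{2-n}a_j^{-2}.
\]
Then $b_j\le N_j^{-11/16}$, so $\sum b_j<\infty$. Condition \ref{Item::Res::Arith} is clear. Condition \ref{Item::Res::Conv} holds because $(a_jb_j)^{-1}\le N_j^n$, while $|z_n|$ stays away from $1$ on compact subsets of $\Omega$. We now drop the index $j$.

On $b\Omega$ we have $|H|=a^{-1}|z_2|(1-\Phi)^{N/2}\le a^{-1}|z_2|e^{-N\Phi/2}$. So $|H|>t$ implies $|z_2|>at$ and
\[
|z_1|^2|z_2|^4+|z''|^2<\frac2N\log\frac{|z_2|}{at}.
\]
Integrating first in $(z_1,z'')\in\C^{n-2}$, we obtain \ref{Item::Res::Up}:
\[
\omega\{|H|>t\}\lesssim\int_{|z_2|>at}|z_2|^{-4}\Big(\frac1N\log\frac{|z_2|}{at}\Big)^{n-2}dA(z_2)\approx N^{2-n}(at)^{-2}=bt^{-2}.
\]

For $N^{-3/16}\le s\le N^{-1/8}$ consider the set
\[
A_s:=\big\{s\le|z_2|<2s,\ |z_1|\le N^{-1/2}s^{-2},\ |z''|\le N^{-1/2}\big\}.
\]
On $A_s$ we have $\Phi\le274/N$. So for large $N$, $|H|\approx s/a$ on the part of $b\Omega$ lying over $A_s$. Since $|A_s|\approx N^{2-n}s^{-2}$, the integral of $|H|^2$ over that part is $\approx b$. The number $a$ is the geometric mean of $N^{-3/16}$ and $N^{-1/8}$. Hence there are $\gtrsim\log N\approx j^3$ dyadic values of $s$ for which $|H|\le1$ over $A_s$, and $\gtrsim j^3$ for which $|H|\ge4$. This proves \ref{Item::Res::Low}, and Lemma~\ref{Lem::Resonance} applies.
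\end{proof}

\begin{proof}[Proof of Theorem~\ref{CounterThm} \ref{Item::Counter::C2}]
Let $\Lambda$ be the convolution of $\log^+|\zeta|$ with a smooth radial probability density supported in $\{|\zeta|<1/2\}$. It is smooth, radial and subharmonic, and its derivatives of each positive order are bounded. It vanishes for $|\zeta|\le1/2$, and $\log^+|\zeta|\le\Lambda(\zeta)\le\log^+|\zeta|+1$.

Put $\eps_j:=2^{-j^4}$ for $j\ge0$, and $N_0:=1$. Choose primes $N_j>3$ with $N_j\ge2^j\eps_j^{-j}N_{j-1}$, and define
\[
\Phi(\zeta):=\Lambda(\zeta/2)+\sum_{j\ge1}\frac2{N_j}\Lambda(\zeta/\eps_j).
\]
The series converges locally uniformly with all its derivatives. So $\Phi$ has the properties listed at the start of this section. Let
\[
H_j:=(\eps_{j-1}/\eps_j)^{1/2}z_2^{N_j},\qquad b_j:=\eps_{j-1}\eps_j.
\]
Clearly $\sum b_j<\infty$. Condition \ref{Item::Res::Arith} holds because the $N_j$ are distinct primes larger than $3$. Condition \ref{Item::Res::Conv} holds because $b_j^{-1}(\eps_{j-1}/\eps_j)^{1/2}\le N_j^3$.

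On $b\Omega$ we have $|z_2|^{N_j}=(1-\Phi)^{N_j/2}\le e^{-N_j\Phi/2}\le\eps_j/|z_1|$. Thus $|H_j|\le b_j^{1/2}/|z_1|$, which gives \ref{Item::Res::Up}.

Now let $\eps_j\le|z_1|\le\eps_{j-1}/2$. There the term $\Lambda(z_1/2)$ and the terms of index $i<j$ in $\Phi$ vanish. For $i>j$ we have $(N_j/N_i)\Lambda(z_1/\eps_i)\le2^{-i}$. Therefore
\[
\tfrac12N_j\Phi(z_1)\le\log(|z_1|/\eps_j)+2.
\]
In particular $N_j\Phi(z_1)^2\to0$ uniformly on this annulus as $j\to\infty$. So for large $j$ we have $|H_j|\approx b_j^{1/2}/|z_1|$ over it. The number $b_j^{1/2}$ is the geometric mean of $\eps_j$ and $\eps_{j-1}$. Hence both integrals in \ref{Item::Res::Low} are $\gtrsim b_j\log(\eps_{j-1}/\eps_j)\approx j^3b_j$ for large $j$. Lemma~\ref{Lem::Resonance} completes the proof.
\end{proof}

\end{document}
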